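\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notion}[theorem]{}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathrm K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rank}{rank}

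\title{Stable homotopy, real rank zero, and Zhang's conjecture on $\K_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a simple, separable, unital, stably finite $\mathrm C^*$-algebra $A$ of real rank zero whose unitary group is connected although $\K_1(A)\neq0$. In fact, for every $n$, some unitary in $M_{n+1}(A)$ has a $\K_1$-class which is not represented in $M_n(A)$. This disproves a conjecture of S.~Zhang. As a consequence, unitarily equivalent homomorphisms from $\C\oplus\C$ to matrix algebras over $A$ may need arbitrarily large stabilizations to become homotopic.

{\sl 2020 MR Subject Classification:} Primary 46L80; Secondary 46L05, 46L35, 19B14.
\end{abstract}

\section{Introduction}

\begin{definition}
For a unital $\mathrm C^*$-algebra $B$, let $G_n(B)$ be the image of the unitary group $U(M_n(B))$ in $\K_1(B)$. These groups increase with $n$, and their union is $\K_1(B)$. The algebra is \emph{$\K_1$-surjective} if $G_1(B)=\K_1(B)$.
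\end{definition}

An, Elliott, Liu and Zhang \cite{AELZ} proved that homomorphisms between one-dimensional NCCW complexes with the same KK-class are stably homotopic: they become homotopic when a common summand is added. They also asked what prevents a homotopy before the summand is added. In one of their examples the two maps are unitarily equivalent, and the obstruction is the $\K_1$-class of the unitary. Obstructions of this kind are governed by the groups $G_n$.

Their theorem was designed for the classification of algebras of real rank zero, and for such algebras the groups $G_n$ have been expected to carry no information. S.~Zhang conjectured that
\[
U(B)/U_0(B)\longrightarrow \K_1(B)
\]
is an isomorphism for every unital $B$ of real rank zero (see \cite[Section 3]{AGOR}). Lin proved that the map is injective \cite{L2}. So the question is whether real rank zero implies $\K_1$-surjectivity.

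Three examples describe the background and the method.

\begin{example}
Let $B=C(S^3)$. Then $U(B)$ is connected, and the identification $S^3=SU(2)$ is a unitary $u\in M_2(B)$ generating $\K_1(B)=\Z$. For $q=\mathrm{diag}(1,0)$, the projection $uqu^*$ is the Hopf map, so it is not homotopic to $q$. Villadsen \cite{V3} showed that $\K_1$-surjectivity can also fail for simple algebras, and Toms \cite{To} has recently done the same for injectivity.
\end{example}

\begin{example}
The conjecture holds for algebras of stable rank one \cite{Ri2} and for purely infinite simple algebras \cite{Cu}. Brown and Pedersen \cite{BP2} proved it for extremally rich algebras of real rank zero. Ara, Goodearl, O'Meara and Raphael \cite[Theorem 3.1]{AGOR} covered all these cases by proving it for every algebra of real rank zero which is \emph{separative}, meaning that $p\oplus p\sim p\oplus q\sim q\oplus q$ implies $p\sim q$.
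\end{example}

\begin{example}\label{BD}
The closure of the periodic band operators on $\ell^2(\Z)$ is a Bunce--Deddens algebra. It has real rank zero, and its $\K_1$-group is detected by the Fredholm index of the compression to a half-line. The index of a unitary is bounded by the dimension of the part of $\ell^2(\Z)$ over a long enough interval. This is no restriction, because long intervals have large dimension.
\end{example}

We replace the compact operators in Example \ref{BD} by an algebra $D$ in which Euler classes prevent every interval, however long, from dominating a given index. The difficulty is to keep these Euler classes while making the algebra simple and of real rank zero. Our main result is the following.

\begin{theorem}\label{main}
There is a simple, separable, unital, stably finite $\mathrm C^*$-algebra $A$ of real rank zero such that $U(A)$ is connected and
\[
0=G_1(A)\subsetneq G_2(A)\subsetneq G_3(A)\subsetneq\cdots .
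\]
In particular, no matrix algebra over $A$ is $\K_1$-surjective.
\end{theorem}

Thus every unitary of $A$ is a limit of unitaries with finite spectrum \cite{L1}, and yet $\K_1(A)$ is not finitely generated. For stable homotopy we obtain an exact count.

\begin{corollary}\label{cor}
For every $n\ge1$ there are unitarily equivalent unital homomorphisms $\psi_1,\psi_2:\C\oplus\C\to M_{2n}(A)$ with the following property. For $r\ge0$, there is a homomorphism $\eta:\C\oplus\C\to M_r(A)$ with $\psi_1\oplus\eta\sim_h\psi_2\oplus\eta$ if, and only if, $r\ge n$.
\end{corollary}

By the results quoted above, a counterexample to the conjecture cannot be separative, and by \cite[Theorem 2.10]{Ri2} our algebra has infinite stable rank. The proof does not pass through either property. The algebra is built from generators and relations, and we do not claim that it is nuclear.

The use of Euler classes and twisted point evaluations is due to Villadsen \cite{V1,V2}. R{\o}rdam \cite{Ro2} obtained an obstruction in a crossed product by $\Z$ from one for finite sums of translates, and our use of intervals follows that idea. The coupling in Lemma \ref{sa} is a discrete form of Liv\v sic's triangular model \cite{Liv}, and Lemma \ref{inv} is in the spirit of \cite{Ro1}.

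Section 2 fixes notation and states the results we quote. Section 3 shows that real rank zero can be reached at an arbitrarily small cost in Euler classes. Section 4 treats periodic operators and their index, and Section 5 constructs $D$. The theorem and its corollary are proved in Section 6.

\section{Preliminaries}

\begin{notion}
Ideals are closed and two-sided. We write $\sim$ and $\precsim$ for Murray--von Neumann equivalence and subequivalence.

We use the following facts from \cite{BP}. Real rank zero passes to matrix algebras and hereditary subalgebras. It implies that self-adjoint elements with finite spectrum are dense, that hereditary subalgebras have approximate units of projections, and that projections lift from quotients. Stable rank one passes to matrix algebras and corners, and implies cancellation of projections. In the unital case it also gives $U/U_0\cong\K_1$ (see \cite{Ri1,Ri2}).

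Denote by $\cR$ the class of $\mathrm C^*$-algebras with real rank zero, stable rank one and trivial $\K_1$-group.
\end{notion}

\begin{theorem}[Lin]\label{lin}
Let $B$ have real rank zero.

{\rm (i)} If $B$ is unital, then $U(B)/U_0(B)\to\K_1(B)$ is injective {\rm\cite[Lemma 2.2]{L2}}.

{\rm (ii)} If $B$ is unital, then the unitaries with finite spectrum are dense in $U_0(B)$ {\rm\cite{L1}}.

{\rm (iii)} If $B$ is $\sigma$-unital and $B\in\cR$, then the multiplier algebra $M(B)$ has real rank zero {\rm\cite{L1}}.
\end{theorem}

\begin{lemma}\label{corner}
Let $B\in\cR$ and let $p\in B$ be a projection. Then $pBp\in\cR$, and its invertible group is connected. Let $h=h^*$ and $a$ be in $pBp$, and let $\varepsilon>0$. There are self-adjoint $x,x'\in pBp$ such that
\[
\|x-h\|<2\varepsilon,\quad x^2\ge\varepsilon'^2p\ \text{ for some }\varepsilon'>\varepsilon,\qquad \|x'\|\le\pi,\quad \big\|a-e^{ix'}|a|\big\|<\varepsilon .
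\]
\end{lemma}

\begin{proof}
Let $\mathfrak J$ be the ideal generated by $p$. Since projections lift, $\K_0(B)\to\K_0(B/\mathfrak J)$ is onto. So $\K_1(pBp)=\K_1(\mathfrak J)$ embeds in $\K_1(B)=0$, and the first assertions follow.

Take $x=h'+\varepsilon\,\mathrm{sign}(h')$, where $h'$ is self-adjoint, invertible in $pBp$ and within $\varepsilon$ of $h$. For $x'$, approximate $a$ by an invertible element and apply Theorem \ref{lin}(ii) to its unitary part.
\end{proof}

\begin{notion}
The letter $Y$ always denotes a finite product of complex projective spaces, possibly a point. An \emph{embedding} of Hilbert modules is a module map preserving inner products. It need not be adjointable.

A \emph{module over $Y$} is a Hilbert $C(Y)$-module which embeds in $C(Y)^M$ for some $M$. The least such $M$ is its \emph{size}. A vector bundle is identified with its module of sections. For modules $\cX$ over $Y$ and $\cX'$ over $Y'$, we write $\cX\boxplus\cX'$ for the direct sum of their pull-backs to $Y\times Y'$. Pull-backs along projections are otherwise left implicit.

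The \emph{defect} $\df(\cX)$ is the least $c$ such that $\cX$ embeds in $E\oplus C(Y)^c$ for some complex vector bundle $E$ with non-zero rational Euler class. We allow $E=0$, whose Euler class is $1$.
\end{notion}

\begin{lemma}\label{defect}
{\rm (i)} If $C(Y)^k$ embeds in $\cX$, then $k\le\df(\cX)$.

{\rm (ii)} $\df(\cX\boxplus\cX')\le\df(\cX)+\df(\cX')$, and $\df(\cX\oplus\cN)\le\df(\cX)+\mathrm{size}(\cN)$.

{\rm (iii)} Let $L$ be the hyperplane bundle over $\C P^c$. Then $L^{\oplus c}$ has defect $0$, and $L^{\oplus(c+1)}$ has a trivial line subbundle.
\end{lemma}

\begin{proof}
In (i) we have $E\oplus C(Y)^c\cong F\oplus C(Y)^k$ for a bundle $F$. Then $E$ and $F$ have the same Chern classes, so $\rank F\ge\rank E$ and $k\le c$. Part (ii) follows from the K\"unneth formula. For (iii), $c_1(L)^c\ne0$, and the $c+1$ homogeneous coordinates have no common zero.
\end{proof}

\section{Perturbation and small extensions}

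\begin{definition}
A \emph{block} $(Y,\cE,C)$ consists of a module $\cE$ over $Y$ with non-zero fibres and a unital $\mathrm C^*$-algebra $C$ such that
\[
\cK(\cE)\subset C\subset\cL(\cE),\qquad \dim C/\cK(\cE)<\infty .
\]
\end{definition}

An irreducible representation of $C$ either kills $\cK(\cE)$ or is the evaluation on a fibre $\cE_y$. So all of them are finite dimensional. Since $\cK(\cE)$ is Morita equivalent to $C(Y)$ and $\K^1(Y)=0$, we have $\K_1(C)=0$.

\begin{definition}
An \emph{extension of order $k$} of $(Y,\cE,C)$ is a block $(Y^k,\cE^{\boxplus k}\oplus\cN,C')$ with a unital homomorphism $\Phi:C\to C'$ of the form
\[
\Phi(a)=a^{\boxplus k}\oplus\varphi(a),\qquad \varphi:C\to\cL(\cN).
\]
Its \emph{excess} is the size of $\cN$.
\end{definition}

Extensions of orders $k_1,k_2$ and excesses $s_1,s_2$ compose to one of order $k_1k_2$ and excess at most $k_2s_1+s_2$. The point of the next two lemmas is that the excess does not depend on $k$.

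\begin{lemma}\label{sa}
Let $(Y,\cE,C)$ be a block, $h=h^*\in C$ and $\eta>0$. There is an $s$ such that, for every $k$, there is an extension of order $k$ and excess at most $s$ in which $\Phi(h)$ is within $4\eta$ of an invertible self-adjoint element.
\end{lemma}

\begin{proof}
Adding a real scalar of modulus less than $\eta$, we may assume that $h$ is invertible modulo $\cK(\cE)$. If $h$ is invertible, take $\cN=0$. Otherwise choose an irreducible representation $\rho$ of $C$ on $H_\rho$ and a unit vector $\xi$ with $\rho(h)\xi=0$.

Regard $\cE$ as a submodule of $C(Y)^M$. Then $\cK(\cE)$ is a hereditary subalgebra of $M_M(C(Y))$. A strictly positive element of it defines a compact operator $\beta:\cE\to C(Y)^M$ which is injective on every fibre. Let $\beta_j:\cE^{\boxplus k}\to C(Y^k)^M$ be $\beta$ applied to the $j$th summand. Set
\[
V=\sum_j\beta_j,\qquad T=i\sum_{j<l}(\beta_l^*\beta_j-\beta_j^*\beta_l),\qquad \tilde h=h^{\boxplus k}+tT,
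\]
where $t>0$ and $\|tT\|<\eta$.

We claim that on each fibre the kernels of $\tilde h$ and $V$ meet only in $0$. Let $v=(v_1,\dots,v_k)$ lie in both. Put $w_l=\beta_lv$ and $u_l=w_1+\dots+w_l$, so that $u_0=u_k=0$. Then $(Tv)_l=i\beta_l^*(u_{l-1}+u_l)$. The imaginary part of the equation $\langle v_l,(\tilde hv)_l\rangle=0$ reads
\[
0=t\,\mathrm{Re}\langle u_l-u_{l-1},u_l+u_{l-1}\rangle=t\big(\|u_l\|^2-\|u_{l-1}\|^2\big).
\]
Hence all $u_l$ vanish, so all $w_l$ vanish, and $v=0$.

It follows that $\tilde h^2+V^*V$ is invertible in every irreducible representation of the algebra $\cK(\cE^{\boxplus k})+\{a^{\boxplus k}:a\in C\}$. So $\tilde h^2+V^*V\ge\gamma$ for some $\gamma>0$. Choose $0<\delta<\eta$ such that $\delta^2<\gamma$ and $[-\delta,\delta]$ misses the spectrum of $h$ modulo $\cK(\cE)$. Put
\[
g=(\delta^2-\tilde h^2)_+^{1/2},\qquad \cF=\overline{g\,\cE^{\boxplus k}}.
\]
The operator $g$ is compact, and $\cK(\cF)$ is the hereditary subalgebra it generates. Since $gV^*Vg\ge(\gamma-\delta^2)g^2$, the element $|Vg|$ is strictly positive in $\cK(\cF)$. So $|Vg|\zeta\mapsto Vg\zeta$ extends to an embedding of $\cF$ in $C(Y^k)^M$.

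Take $\cN=H_\rho\otimes\cF$ and $\varphi=\rho\otimes1$. The excess is at most $s=M\dim\rho$. On $\cE^{\boxplus k}\oplus(\xi\otimes\cF)$, where $\Phi(h)=h^{\boxplus k}\oplus0$, define
\[
x=\begin{pmatrix}\tilde h&g\\ g&-\tilde h|_{\cF}\end{pmatrix}.
\]
Then $x^2$ is diagonal with entries $\tilde h^2+g^2\ge\delta^2$, and $\|x-\tilde h\oplus0\|\le2\delta$. On $\xi^\perp\otimes\cF$ let $x$ be a constant invertible self-adjoint matrix within $\eta$ of $\rho(h)|_{\xi^\perp}$. Then $x$ is self-adjoint, invertible and within $3\eta$ of $\Phi(h)$.

Let $C'$ be generated by the compact operators, $\Phi(C)$ and $x$. Modulo compact operators, $C'$ is contained in the direct sum of the images of $C$ and of $\mathrm{End}(H_\rho)\otimes \mathrm C^*(1,\tilde h|_\cF)$. Both are finite dimensional, because $(\tilde h|_\cF)^2=\delta^2-g^2$. So we have a block.
\end{proof}

\begin{lemma}\label{inv}
Let $(Y,\cE,C)$ be a block, $a\in C$ and $\eta>0$. There is an $s$ such that, for every $k$, there is an extension of order $k$ and excess at most $s$ in which $\Phi(a)$ is within $\eta$ of an invertible element.
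\end{lemma}

\begin{proof}
The invertible group of $C/\cK(\cE)$ is dense and connected. So after a small perturbation $a=g(1+xy^*)$, with $g\in C$ invertible and $x,y\in\cK(C(Y)^r,\cE)$ for some $r$. We may assume that $a$ is not invertible. Choose an irreducible representation $\rho$ in which $1+xy^*$ is singular. Take $\cN=H_\rho\otimes C(Y^k)^{2r}$ and $\varphi=\rho\otimes1$, and let $C'$ be the sum of $\Phi(C)$ and the compact operators.

The closure $\Gamma$ of the invertible elements of $C'$ is closed under products and contains all projections. Up to invertible factors, $\varphi(1+xy^*)$ is a projection vanishing on a summand $C(Y^k)^{2r}$. Hence $\Phi(a)$ is a product of invertible elements, a projection, and the $k$ elements
\[
(1+x_jy_j^*)\oplus0_r\oplus0_r=\big((1+x_jy_j^*)\oplus1_r\oplus0_r\big)\big(1\oplus0_r\oplus1_r\big).
\]
Here $x_j,y_j$ refer to the $j$th copy of $\cE$, and each element is the identity on the summands not shown.

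Both $(1+x_jy_j^*)\oplus1_r$ and $1\oplus(1+y_j^*x_j)$ arise from $\left(\begin{smallmatrix}1&x_j\\-y_j^*&1\end{smallmatrix}\right)$ by elementary operations. For $b=1+y_j^*x_j$, the matrix $b\oplus0_r$ is the limit as $t\to0$ of the invertible matrices $\left(\begin{smallmatrix}b&t\\t&0\end{smallmatrix}\right)$. So every factor lies in $\Gamma$, and $\Phi(a)\in\Gamma$.
\end{proof}

\begin{proposition}\label{complete}
Let $(Y,\cE,C)$ be a block and $\delta>0$. There is a sequence of extensions $C=C_0\to C_1\to\cdots$ such that $\varinjlim C_i\in\cR$, and the excess of each composite $C\to C_i$ is at most $\delta$ times its order.
\end{proposition}

\begin{proof}
Apply Lemmas \ref{sa} and \ref{inv} alternately. Arrange that every element of a countable dense subset of each $C_i$, and of its self-adjoint part, is treated with arbitrarily small tolerance. At the $i$th step choose $k\ge2^is/\delta$. The limit has real rank zero and stable rank one, and its $\K_1$-group is $\varinjlim\K_1(C_i)=0$.
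\end{proof}

\section{Periodic operators}

\begin{definition}
A \emph{shift algebra} is a separable $\mathrm C^*$-algebra $D$ with an automorphism $\alpha$ and orthogonal projections $p_j$ $(j\in\Z)$, such that $\alpha(p_j)=p_{j+1}$ and $\sum_jp_j=1$ strictly in $M(D)$. For $I\subset\Z$ put $p_I=\sum_{j\in I}p_j$. An element is \emph{local} if it lies in $p_IDp_I$ for a finite interval $I$. For a local $y$ and $s\ge1$ put
\[
\Pi_s(y)=\sum_{t\in\Z}\alpha^{ts}(y)\in M(D).
\]
Denote by $A(D)$ the norm closure of the set of all such elements.
\end{definition}

The elements $\Pi_s(y)$ are exactly the multipliers $x$ which are \emph{periodic} ($\alpha^s(x)=x$ for some $s$) and \emph{banded} ($p_ixp_j=0$ when $|i-j|$ exceeds some bandwidth $b$). So $A(D)$ is a separable unital $\mathrm C^*$-algebra.

\begin{proposition}\label{rr0}
If $D\in\cR$, then $A(D)$ has real rank zero.
\end{proposition}

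\begin{proof}
Let $h$ be self-adjoint and periodic with bandwidth $b$, and let $\varepsilon>0$. Put $h_+=p_{\ge0}hp_{\ge0}$. By Theorem \ref{lin}(iii), $h_+$ is within $\varepsilon$ of an element $\sum\lambda_iq_i$, where the $q_i\in M(D)$ are orthogonal projections with sum $p_{\ge0}$. Each $q_iDq_i$ has an approximate unit of projections. Their sums form an approximate unit for $p_{\ge0}Dp_{\ge0}$ which commutes with $\sum\lambda_iq_i$. A small perturbation of a late member gives an $N$ and a projection $q$ with
\[
p_{[0,b)}\le q\le p_{[0,N)},\qquad\|[q,h_+]\|<3\varepsilon .
\]
Put $Q=p_{<0}+q$. The element $h-h_+-p_{<0}hp_{<0}$ lies in the corner of $p_{[-b,b)}\le Q$. Hence $[Q,h]=[q,h_+]$.

Let $s\ge N+b$ be a period of $h$. The projections $Q_t=\alpha^{ts}(Q)$ increase. Their differences $E_t=Q_{t+1}-Q_t$ satisfy $E_t\le p_{[ts,(t+1)s+N)}$, and they have strict sum $1$. We have $E_thE_{t'}=0$ for $|t-t'|\ge2$, and $\|E_{t+1}hE_t\|<3\varepsilon$. So $\|h-\Pi_s(E_0hE_0)\|\le6\varepsilon$.

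Choose a self-adjoint $x$, invertible in $E_0DE_0$ and within $\varepsilon$ of $E_0hE_0$. Then $\Pi_s(x)$ is invertible and within $7\varepsilon$ of $h$.
\end{proof}

\begin{proposition}\label{simple}
Suppose that, for every $s\ge1$, the only $\alpha^s$-invariant ideals of $D$ are $0$ and $D$. Then $A(D)$ is simple.
\end{proposition}

\begin{proof}
Let $a$ be a positive element of norm one in an ideal $\mathfrak J$ of $A(D)$. Choose a positive periodic banded $a_0$ with $\|a-a_0\|<1/3$, and a finite interval $I$ with $y=(p_Ia_0p_I-1/3)_+\neq0$. Let $s$ be a period of $a_0$ larger than the sum of $|I|$ and the bandwidth, and put $E=\Pi_s(p_I)$. Since $EaE\in\mathfrak J$, we have
\[
\Pi_s(y)=(Ea_0E-1/3)_+\in\mathfrak J .
\]
The elements $\alpha^{ts}(y)$ generate $D$ as an ideal. So $p_{[0,s)}=\sum_ix_i^*\Pi_s(y)x_i$ for finitely many local $x_i$. For a large multiple $s'$ of $s$,
\[
\sum_i\Pi_{s'}(x_i)^*\,\Pi_s(y)\,\Pi_{s'}(x_i)=\Pi_{s'}(p_{[0,s)}).
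\]
Apply $\alpha^{ts}$, which fixes $\Pi_s(y)$, and sum over $0\le t<s'/s$. This gives $1\in\mathfrak J$.
\end{proof}

\begin{notion}
Two projections $Q,Q'$ over $M(D)$ whose difference has entries in $D$ have a difference class $[Q,Q']\in\K_0(D)$. It is the class $[(Q,Q')]-[(Q',Q')]$ in the split extension $\{(a,b)\in M(D)^2:a-b\in D\}$ of $M(D)$ by $D$. It is additive for orthogonal sums and invariant under norm homotopies of such pairs. It equals $[Q]-[Q']$ when both projections are over $D$.

The projection $p_{\ge0}$ commutes with $A(D)$ modulo $D$. For $u\in U(M_n(A(D)))$ and $P=1_n\otimes p_{\ge0}$, set
\[
\ind(u)=[uPu^*,P]\in\K_0(D).
\]
This is invariant under homotopy and under $u\mapsto u\oplus1$. So it depends only on the class of $u$ in $\K_1(A(D))$.
\end{notion}

\begin{lemma}\label{index}
Let $u\in U(M_n(A(D)))$.

{\rm (i)} There are an $N$ and a projection $g\le1_n\otimes p_{[-N,N)}$ with $\ind(u)=[g]-n[p_{[0,N)}]$.

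{\rm (ii)} If $\alpha^s(u)=u$, then $\alpha^s$ fixes $\ind(u)$.

{\rm (iii)} If $D\in\cR$, $n=1$, $u$ is periodic and $\ind(u)=0$, then $u\in U_0(A(D))$.
\end{lemma}

\begin{proof}
(i) Put $\varepsilon=1/10$. The difference $uPu^*-P$ is a limit of local elements. So, for large $N$, the projection $uPu^*$ is within $\varepsilon$ of a projection $g+1_n\otimes p_{\ge N}$, with $g$ as stated.

(ii) We have $P=\alpha^s(P)+q$ with $q=1_n\otimes p_{[0,s)}$, and $[uqu^*]=[q]$ in $\K_0(D)$.

(iii) By cancellation there is a unitary $y_0$ in the corner of $p_{[-N,N)}$ with $y_0gy_0^*=p_{[0,N)}$. Choose a periodic banded $u_0$ within $\varepsilon$ of $u$. Let $s$ be a common period of $u$ and $u_0$, larger than the sum of $2N$ and the bandwidth. By Lemma \ref{corner}, the unitary $y=1+\Pi_s(y_0-p_{[-N,N)})$ lies in $U_0(A(D))$.

Since $y(g+p_{\ge N})y^*=P$, we have $\|[yu,P]\|<\varepsilon$. Hence $\|[yu_0,p_{\ge ts}]\|<3\varepsilon$ for all $t$. The element $yu_0$ is tridiagonal with respect to the projections $p_{[ts,(t+1)s)}$. Therefore $yu$ is within $7\varepsilon<1$ of $\Pi_s(v)$, where $v=p_{[0,s)}yu_0p_{[0,s)}$. So $v$ is invertible in its corner, and $yu$ is connected to $\Pi_s(v)$ through invertible elements. By Lemma \ref{corner}, $\Pi_s(v)$ is connected to $1$.
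\end{proof}

\section{The coefficient algebra}

\begin{notion}\label{tower}
We construct shift algebras $D_0\to D_1\to\cdots$, starting from $D_0=c_0(\Z)$. Finite-dimensional representations are always non-degenerate. They kill all but finitely many $p_j$. We write $\rho_i=\rho\circ\alpha^{-i}$ for the translates of a representation $\rho$.

At level $m$ we choose a finite interval $I_m$. For each $j\in\Z$ we adjoin finitely many generators \emph{attached to $j+I_m$}, which are required to lie in the corner of $p_{j+I_m}$. The algebra $D_m$ is universal for $D_{m-1}$ and these generators, subject to the relations listed below. The relations are translation invariant, so $\alpha$ extends to $D_m$.

For a finite interval $I$, let $D_m(I)\subset D_m$ be generated by the $p_j$ with $j\in I$ and by the generators of levels at most $m$ attached to subintervals of $I$. The union of these subalgebras is dense in $D_m$. There are six kinds of level.

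\medskip
(R) Given $h=h^*\in D_{m-1}(I_m)$ and $\varepsilon>0$, adjoin self-adjoint $x_j$ with
\[
\|x_j-\alpha^j(h)\|\le2\varepsilon,\qquad x_j^2\ge\varepsilon^2p_{j+I_m}.
\]

(G) Given $a\in D_{m-1}(I_m)$ and $\varepsilon>0$, adjoin self-adjoint $x_j$ with
\[
\|x_j\|\le\pi,\qquad\big\|\alpha^j(a)-e^{ix_j}|\alpha^j(a)|\big\|\le\varepsilon .
\]

(K) Given projections $a,a'\in D_{m-1}(I_m)$ such that $[a]-[a']\in\K_0(D_{m-1})$ is fixed by a positive power of $\alpha$, adjoin $x_j$ with
\[
x_j^*x_j=\alpha^j(a),\qquad x_jx_j^*=\alpha^j(a').
\]

(W) Given $1\le n\le m$, choose a non-zero finite-dimensional representation $\rho$ of $D_{m-1}$. After a translation, $\rho(p_{[0,\ell)})=1$ for some $\ell$. Put $I_m=[0,2\ell)$. Adjoin the entries of $(n+1)\times(n+1)$ matrices $e_j,e_j',v_j$, where $e_j$ and $e_j'$ are orthogonal subprojections of $1_{n+1}\otimes p_{[j,j+\ell)}$ and
\[
v_j^*v_j=e_j+e'_{j+\ell},\qquad v_jv_j^*=e_j'+e_{j+\ell}.
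\]

For the last two kinds we are given a positive $a\in D_{m-1}(I)$ and an integer $s\ge|I|$.

\medskip
(Z) If every finite-dimensional representation of $D_{m-1}$ kills $a$, adjoin nothing and impose $\alpha^j(a)=0$ for all $j$.

\medskip
(F) Otherwise, rescale $a$ so that $1$ is an eigenvalue of $\sigma(a)$ for some finite-dimensional representation $\sigma$. Put $\rho=\sigma_0\oplus\dots\oplus\sigma_{s-1}$ and $b=\sum_{|t|\le T}\alpha^{ts}(a)$. The summands of $b$ are orthogonal, and $\rho(\alpha^r(a))$ has the eigenvalue $1$ for $0\le r<s$. So we can fix $T$ large enough that
\begin{equation}\label{seed}
1\text{ is an eigenvalue of }\rho_i(\alpha^j(b))\text{ whenever }j=i\text{ or }\rho_i(p_j)\ne0 .
\end{equation}
Choose $I_m\ni0$ with $b\in D_{m-1}(I_m)$. Put $d=\dim\rho$ and $c=(2m+1)d$. Adjoin the entries of columns $x_j$ of length $c+1+d$ with
\[
x_j^*x_j=p_j,\qquad\alpha^j(b)x_j=x_j .
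\]
By \eqref{seed}, these relations can be solved in each $\rho_i$ by columns of length $d$.

\medskip
Every $D_m$ has a non-zero finite-dimensional representation, so (W) is always available. Indeed, at a level (F) the representation $\rho$ extends to $D_m$. At any other level, every finite-dimensional representation $\sigma$ of $D_{m-1}$ extends. For (W), let the new generators be zero. For (K), note that $\rank\sigma(\alpha^j(a))-\rank\sigma(\alpha^j(a'))$ is periodic in $j$ and zero for large $j$.

By the usual diagonal bookkeeping we arrange that every $n\ge1$ is used in a level (W). We also arrange that, for all $m$ and $I$, the images of the following data are used at later levels:
\begin{itemize}
\item countable dense sets of $h$ and $a$ in $D_m(I)$, with all rational $\varepsilon>0$, in (R) and (G);
\item all admissible pairs from a countable dense set of projections of $D_m(I)$, in (K);
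\item all $a=(a_0-1/3)_+$, for $a_0$ in a countable dense subset of $D_m(I)_+$, with all $s\ge|I|$, in (Z) or (F).
\end{itemize}
Put $D=\varinjlim D_m$.
\end{notion}

\begin{lemma}\label{props}
{\rm (i)} $D\in\cR$.

{\rm (ii)} For $s\ge1$, the only $\alpha^s$-invariant ideals of $D$ are $0$ and $D$.

{\rm (iii)} If $a,a'\in D$ are projections and $[a]-[a']$ is fixed by a positive power of $\alpha$, then $a\sim a'$.

{\rm (iv)} $A(D)$ has a tracial state.
\end{lemma}

\begin{proof}
(i) Elements $y+\lambda(1-p_I)$, with $y$ in the image of some $D_m(I)$ and $\lambda\neq0$, are dense in the unitization of $D$. So the levels (R) give real rank zero. The levels (G) show that the identity component of the invertible group of the unitization is dense. Hence $D$ has stable rank one and this group is connected, so $\K_1(D)=0$.

(ii) Let $\mathfrak J\ne0$ be such an ideal, and let $y\in\mathfrak J_+$ have norm one. If one of the chosen $a_0$ is within $1/3$ of $y$ in $D$, then $a=(a_0-1/3)_+$ is a non-zero element of $\mathfrak J$. The level which treats $a$ with a multiple of $s$ must be of kind (F). There $b\in\mathfrak J$, so $p_0=x_0^*bx_0\in\mathfrak J$. The same applies to each $\alpha^{-j}(\mathfrak J)$, so $\mathfrak J$ contains every $p_j$.

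(iii) Up to equivalence the two projections come from some $D_m(I)$. The invariance of the class also holds at some finite level. So a level (K) applies.

(iv) Let $\mathrm{tr}_m$ be the tracial state of $M(D_m)$ given by a non-zero finite-dimensional representation. For a periodic banded $x\in M(D_k)$, put $\tau(x)=\lim_\omega\mathrm{tr}_m(x)$, where $\omega$ is a free ultrafilter. We have $|\mathrm{tr}_m(x)|\le\max_j\|p_jxp_j\|_{D_m}$, and the maximum may be taken over one period. So $|\tau(x)|$ is at most the norm of the image of $x$ in $A(D)$. These images form a dense $*$-subalgebra, so $\tau$ defines a tracial state.
\end{proof}

The rest of this section shows that the later levels do not destroy the Euler class obstruction available at a level (W).

\begin{notion}
Fix $n$ and a level $m_0$ of kind (W) for $n$, with its $\ell$, $e_j$ and $e_j'$. Fix $N\ge2$, and put
\[
I=[-N\ell,N\ell),\qquad f=e_0'\oplus(1_n\otimes p_I)\in M_{2n+1}(D_{m_0}(I)).
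\]
\end{notion}

\begin{definition}\label{model}
Let $m\ge m_0$ and $R\ge1$ be integers. An \emph{$R$-model of $D_m$, supported in a finite set $J$}, consists of
\begin{itemize}
\item a block $(Y,\cE,C)$ and a homomorphism $\mu:D_m\to C$ with $\mu(p_J)=1$;
\item an orthogonal decomposition $\cE=\cP\oplus\cS$ of modules, where $\cP$ is a vector bundle;
\item an integer $k\ge1$, and a projection $z\le\mu(p_I)$ in $\cK(\cE)$ commuting with $\mu(D_m(I))$.
\end{itemize}
For a projection $q\in M_r(D_m(I))$ write $\cE(q)=(1-z)\mu(q)\cE^r$. We require:

(1) $z\cE\cong H_\tau\otimes C(Y)^k$, with $D_m(I)$ acting by $\tau\otimes1$ for a finite-dimensional representation $\tau$;

(2) $C(Y)^k$ embeds in $\cE(e_0)$;

(3) $\df\big(\cE(f)\oplus\cS^R\big)\le k/R$.
\end{definition}

The summand $z\cE$ carries a constant flow in the opposite direction. It allows the model to have finite support, although the flow in the complement of $z$ is non-zero over $I$.

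\begin{proposition}\label{persist}
For every $m\ge m_0$ there is a finite set $J\supset I$ such that $D_m$ has an $R$-model supported in $J$ for every $R$.
\end{proposition}

\begin{proof}
We use induction on $m$.

\medskip
\emph{The level $m_0$.} Let $\rho$ be the representation chosen at this level, and let $d=\dim\rho$. Take $Y=(\C P^{nd})^{2N}$, with hyperplane bundles $L_t$ for $-N\le t<N$. Let $D_{m_0-1}$ act on
\[
\cE=\bigoplus_{t=-N}^{N-1}H_\rho\otimes\big(L_t\oplus C(Y)\big)
\]
by $\bigoplus_t\rho_{t\ell}\otimes1$. Let $z$ be the projection onto the summands $H_\rho\otimes C(Y)$.

For $-N\le t<N$, let $e_{t\ell}$ project onto a trivial line in $(H_\rho\otimes L_t)^{n+1}$; this exists by Lemma \ref{defect}(iii). Let $e'_{t\ell}$ project onto a constant line in the $t$th copy of $(H_\rho\otimes C(Y))^{n+1}$. For $-N\le t<N-1$, let $v_{t\ell}$ carry $e_{t\ell}$ to $e_{(t+1)\ell}$, and carry $e'_{(t+1)\ell}$ to $e'_{t\ell}$ by a constant map. At the two ends, let $v_{(-N-1)\ell}$ carry $e'_{-N\ell}$ to $e_{-N\ell}$, and let $v_{(N-1)\ell}$ carry $e_{(N-1)\ell}$ to $e'_{(N-1)\ell}$. All other new generators are zero.

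The relations hold. Only the two end generators fail to commute with $z$, and they are not attached to subintervals of $I$. Take $C=\cK(\cE)$, $\cS=0$ and $k=1$. Then $\cE(e_0)$ is a trivial line, and $\cE(f)=\bigoplus_tL_t^{\oplus nd}$ has defect zero. This is an $R$-model for all $R$, supported in $I$.

\medskip
\emph{Later levels of kind {\rm(W)} or {\rm(Z)}.} For (W), send the new generators to zero. For (Z), note that the finite-dimensional representations of $C$ separate its elements, so $\mu$ factors through $D_m$.

\medskip
\emph{Levels of kind {\rm(R)}, {\rm(G)} or {\rm(K)}.} Start with a $2R$-model of $D_{m-1}$. Apply Proposition \ref{complete} to its block with $\delta=1/(2R(2n+1+R))$, and let $B\in\cR$ be the limit. Only finitely many $j$ have $\mu(p_{j+I_m})\ne0$. For the others, put $x_j=0$.

If $j+I_m\not\subset I$, we solve the relations for $x_j$ in $B$. If $j+I_m\subset I$, the data commute with $z$. In that case we solve the relations separately: in $zCz$, by a solution for $\tau$ tensored with $1$, and in $(1-z)B(1-z)$. For (R) and (G) this is possible by Lemma \ref{corner}.

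For (K), the class $[\mu(\alpha^j(a))]-[\mu(\alpha^j(a'))]\in\K_0(C)$ is periodic in $j$ and zero for large $j$. So it is always zero. By cancellation in $B$, it remains to show that, when $j+I_m\subset I$, the integer
\[
r=\rank\tau(\alpha^j(a))-\rank\tau(\alpha^j(a'))
\]
vanishes. Suppose that $r>0$; the case $r<0$ is symmetric. Let $\theta\le z$ project onto a free module of rank $rk$. By (1),
\[
[(1-z)\mu(\alpha^j(a))]+[\theta]=[(1-z)\mu(\alpha^j(a'))].
\]
Hence $\theta\precsim(1-z)\mu(p_I)$ in $B$, and so at a finite stage, say of order $k_1$. Then a free module of rank $kk_1$ embeds in $\cE(p_I)^{\boxplus k_1}\oplus\cN$. By (3), this module has defect at most $kk_1/2+\delta k_1<kk_1$. This contradicts Lemma \ref{defect}(i).

Solutions of the strict inequalities in Lemma \ref{corner}, and equivalences of projections, can be found at a finite stage of an inductive limit. So all the $x_j$ can be found in a single extension $\Phi:C\to C'$, on $\cE'=\cE^{\boxplus k_1}\oplus\cN$, where $\cN$ has size at most $\delta k_1$. They extend $\Phi\circ\mu$ to $\mu':D_m\to C'$, with the same support. Put
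\[
k'=kk_1,\qquad z'=z^{\boxplus k_1}\oplus0,\qquad\cS'=\cS^{\boxplus k_1}\oplus\cN .
\]
If $j+I_m\subset I$, then $\mu'(x_j)$ is the sum of an element of $\Phi(zCz)$ and an element orthogonal to $\Phi(z)\ge z'$. So $z'$ commutes with $\mu'(D_m(I))$, and (1) and (2) hold. Finally, $\cE'(f)\oplus\cS'^R$ embeds in $(\cE(f)\oplus\cS^R)^{\boxplus k_1}\oplus\cN^{2n+1+R}$. So its defect is at most
\[
\frac{kk_1}{2R}+\frac{k_1}{2R}\le\frac{k'}{R}.
\]

\medskip
\emph{Levels of kind {\rm(F)}.} Let $\rho,b,c,d$ be as in \ref{tower}, and let $J$ be the set given by the induction hypothesis. Start with an $R'$-model of $D_{m-1}$ supported in $J$, where
\[
R'=c|J|+R(1+d|J|).
\]
Choose $t$ such that $\cP$ is a summand of $C(Y)^t$. Let $Y'=Y\times(\C P^c)^{t|J|}$, with hyperplane bundles $L_{i,r}$ for $i\in J$ and $1\le r\le t$. Over $Y'$ put
\[
\cZ=z\cE,\qquad\cT_i=\bigoplus_{r=1}^tL_{i,r},\qquad\cG_i=\cZ\oplus\cT_i\oplus\cS,\qquad\cE'=\cE\oplus\bigoplus_{i\in J}H_\rho\otimes\cG_i .
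\]
Let $D_{m-1}$ act by $\mu'=\mu\oplus\bigoplus_i\rho_i\otimes1$. The support of $\mu'$ lies in a finite set which depends only on $J$ and $\rho$.

Up to vector bundles, $\cE'$ is the module $\cS'=\cS^{1+d|J|}$. So $\cL(\cE')/\cK(\cE')$ is the algebra of matrices of order $1+d|J|$ over $\cL(\cS)/\cK(\cS)$, formed over $Y'$. Let $C'$ be the preimage of the matrices with entries in the image of $C/\cK(\cE)$. This gives a block, and $\mu'(D_{m-1})\subset C'$.

By Lemma \ref{defect}(iii), $\cT_j^{c+1}$ contains a free module of rank $t$. So there is an adjointable isometry $W_j:\cE\to(\cT_j\oplus\cS)^{c+1}$ which maps $\cP$ into $\cT_j^{c+1}$ and maps $\cS$ identically onto the first copy of $\cS$. Define an isometry $V_j:\cE\to\cG_j^{c+1}$ by sending $z\cE$ identically onto the first copy of $\cZ$ and using $W_j$ on $(1-z)\cE$. By \eqref{seed}, there is a unit vector $\xi\in H_\rho$ with $\rho_j(\alpha^j(b))\xi=\rho(b)\xi=\xi$.

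We now define the column $x_j$. For $j\in J$, its first $c+1$ entries form the map
\[
\zeta\longmapsto\xi\otimes V_j\mu(p_j)\zeta\qquad(\zeta\in\cE)
\]
into $(H_\rho\otimes\cG_j)^{c+1}$, and they vanish on the other summands of $\cE'$. For $j\notin J$ these entries are zero. The last $d$ entries vanish on $\cE$. On $H_\rho\otimes\cG_i$ they are a solution of length $d$ for $\rho_i$, tensored with $1$. All entries lie in $C'$, and the relations (F) hold.

Keep $k$, and put
\[
z'=z\oplus\bigoplus_{i\in J}\rho_i(p_I)\otimes1_\cZ .
\]
This commutes with $\mu'(D_{m-1}(I))$. If $j+I_m\subset I$, then $\rho_j(p_I)\xi=\xi$, so $z'$ also commutes with the entries of $x_j$. On $z'\cE'$ these entries are constant matrices tensored with the identity of $C(Y')^k$. This proves (1), and (2) is inherited.

For (3), note that $\rank\rho_i(f)\le(2n+1)d\le c$, because $n\le m$. Therefore $\cE'(f)\oplus\cS'^R$ embeds in
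\[
\big(\cE(f)\oplus\cS^{R'}\big)\boxplus\bigoplus_{i,r}L_{i,r}^{\oplus c}.
\]
By Lemma \ref{defect}, its defect is at most $k/R'\le k/R$.
\end{proof}

\begin{proposition}\label{noncomp}
Let $e_0,e_0'$ come from a level {\rm(W)} for $n$. There is no finite interval $I$ such that $e_0\precsim e_0'\oplus(1_n\otimes p_I)$ over $D$.
\end{proposition}

\begin{proof}
Otherwise, after enlarging $I$ to an interval $[-N\ell,N\ell)$, we have $e_0\precsim f$ over $D_m(I)$ for some $m\ge m_0$. Take a $2$-model of $D_m$. The partial isometry commutes with $z$, so $\cE(e_0)$ embeds in $\cE(f)$. Then (2), (3) and Lemma \ref{defect}(i) give $k\le k/2$, which is absurd.
\end{proof}

\section{Stable homotopy}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A=A(D)$. By Lemma \ref{props} and Propositions \ref{rr0} and \ref{simple}, $A$ is simple, has real rank zero and has a tracial state. The trace is faithful, so $A$ is stably finite.

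Every unitary of $A$ is a limit of periodic unitaries, namely the unitary parts of periodic banded approximations. Let $u\in U(A)$ be periodic. By Lemma \ref{index}(i) and (ii), $\ind(u)$ is a difference of classes of two projections in $D$, and it is fixed by a power of $\alpha$. So $\ind(u)=0$ by Lemma \ref{props}(iii), and $u\in U_0(A)$ by Lemma \ref{index}(iii). Thus $U(A)$ is connected and $G_1(A)=0$.

Now fix $n\ge1$ and a level (W) for $n$. Put
\[
w=\Pi_\ell(v_0)+1-\Pi_\ell(e_0+e_0')\in M_{n+1}(A).
\]
The sources of the $v_{t\ell}$ are orthogonal and have sum $\Pi_\ell(e_0+e_0')$, and the same holds for their ranges. So $w$ is unitary. With $P=1_{n+1}\otimes p_{\ge0}$ we have
\[
wPw^*=(P-e_0)+v_{-\ell}e_0'v_{-\ell}^*,
\]
and hence $\ind(w)=[e_0']-[e_0]$.

Suppose that $[w]\in G_n(A)$. By Lemma \ref{index}(i) there are an $N$ and a projection $g$ such that
\[
[e_0]+[g]=[e_0']+n[p_{[0,N)}]\quad\text{in }\K_0(D).
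\]
Since $D$ has cancellation, $e_0\precsim e_0'\oplus(1_n\otimes p_{[0,N)})$. This contradicts Proposition \ref{noncomp}. So $[w]\in G_{n+1}(A)\setminus G_n(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $u\in U(M_{2n}(A))$ with $[u]\notin G_{2n-1}(A)$. Put
\[
\psi_1(\lambda,\lambda')=\lambda1_n\oplus\lambda'1_n,\qquad\psi_2=u\,\psi_1\,u^* .
\]
Suppose that $\psi_1\oplus\eta\sim_h\psi_2\oplus\eta$ in $M_{2n+r}(A)$, and let $q=(\psi_1\oplus\eta)(1,0)$. Then $q$ is homotopic to its conjugate by $u\oplus1_r$. So $u\oplus1_r=u_0(u_1+u_2)$, where $u_0$ is connected to $1$, and $u_1,u_2$ are unitaries in the corners of $q$ and $1-q$. Both of these projections are subequivalent to $1_{n+r}$. Hence $[u]\in G_{n+r}(A)$, and $r\ge n$.

Conversely, let $r\ge n$ and $\eta(\lambda,\lambda')=\lambda'1_r$. The unitary $u'=1_n\oplus u^*\oplus1_{r-n}$ commutes with $\psi_1\oplus\eta$. So $(u\oplus1_r)u'$ conjugates $\psi_1\oplus\eta$ to $\psi_2\oplus\eta$. Its $\K_1$-class is zero, so it is connected to $1$ by Theorem \ref{lin}(i). This gives the homotopy.
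\end{proof}

\end{document}
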